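\documentclass[12pt]{article}
\usepackage{fullpage,enumitem}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\cc}[1][n]{\{0,1\}^{#1}}
\newcommand{\bb}{\mathcal{B}_n}
\newcommand{\dist}{{\sf distance}}
\newcommand{\maxstretch}{{\sf maxStretch}}
\newcommand{\avgstretch}{{\sf avgStretch}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{definition}[corollary]{Definition}
\newtheorem{claim}[corollary]{Claim}
\newtheorem{problem}[corollary]{Problem}

\begin{document}

\title{Bijections of Constant Stretch between the Boolean Cube \\ and Every Set of Equal Volume}
\author{Claude}
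\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Benjamini, Cohen and Shinkar proved that the Boolean cube and the Hamming ball of equal volume can be mapped onto each other with constant stretch. We replace the ball by an arbitrary set. We show that there is an absolute constant $C$ such that every $A \subseteq \cc[n+1]$ of size $2^n$ admits bijections $\psi \colon \cc \to A$ and $\phi \colon A \to \cc$ with
\[
\avgstretch(\psi) \le C \qquad\text{and}\qquad \maxstretch(\phi) \le C .
\]
In this generality the average in the first bound cannot be replaced by a maximum.

\medskip

The first bound settles a problem of Benjamini, Cohen and Shinkar, who asked whether some set of density $1/2$ requires unbounded average stretch. The best previous bound for general sets was $O(\sqrt n)$, due to Boczkowski and Shinkar. We also deduce that any two sets of density $1/2$ admit a random bijection that stretches every distance by a constant factor in expectation.
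\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Subsets of $\cc[n+1]$ of density $1/2$ come in many shapes. They include the subcube $\cc$, the Hamming ball $\bb = \{z \in \cc[n+1] \colon |z| > n/2\}$ for even $n$, the strings of even weight, and sets with no visible structure at all. One way to compare such a set $A$ with the subcube is to ask how well a bijection between the two can respect the Hamming distance. For maps $\psi \colon \cc \to A$ and $\phi \colon A \to \cc$, let
\begin{align*}
\avgstretch(\psi) &= \Ex_{x \sim \cc,\; i \sim [n]} \big[\dist(\psi(x),\psi(x+e_i))\big], \\
\maxstretch(\phi) &= \max_{z \ne z' \in A} \frac{\dist(\phi(z),\phi(z'))}{\dist(z,z')} .
\end{align*}
The maximum stretch of $\psi$ is defined in the same way as that of $\phi$.

Lovett and Viola~\cite{LV} asked for a proof that every bijection from $\cc$ to $\bb$ has large average stretch. Benjamini, Cohen and Shinkar~\cite{BCS} showed that the opposite holds. Their main theorem gives a bijection $\cc \to \bb$ with maximum stretch at most $4$, whose inverse has maximum stretch at most $5$. The construction uses a partition of the cube into symmetric chains, and is specific to the ball. They asked whether another set could take the place of the ball in the question of Lovett and Viola.

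\begin{problem}[{\cite[Section 5]{BCS}}]\label{prob:main}
Are there sets $A \subseteq \cc[n+1]$ of density $1/2$ for which all bijections $\cc \to A$ have average stretch $\omega(1)$?
\end{problem}

\noindent
The problem was raised again in~\cite{RS,JS,BS}. Rao and Shinkar~\cite{RS} showed that a random set is not an example, and Johnston and Scott~\cite{JS} showed that a random set is even bi-Lipschitz equivalent to the cube. Boczkowski and Shinkar~\cite{BS} studied the two candidates proposed in~\cite{BCS}. They obtained average stretch $O(1)$ for {\sf Recursive-Majority-of-Three} and $O(\log n)$ for {\sf Tribes}.

For a general set, a natural approach is to move each point as little as possible. It is shown in~\cite{BS} that an average displacement of $O(\sqrt n)$ always suffices, and this gives average stretch $O(\sqrt n)$ by the triangle inequality. To our knowledge no better general bound was known. Since the ball already requires displacement $\Omega(\sqrt n)$, any improvement has to make neighboring points move together.

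\subsection{Our Results}

We show that constant stretch is attainable in each direction, with no assumption on the set.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that the following hold for every $n \ge 1$ and every $A \subseteq \cc[n+1]$ of size $2^n$.
\begin{enumerate}
\item There is a bijection $\psi \colon \cc \to A$ with $\avgstretch(\psi) \le C$.
\item There is a bijection $\phi \colon A \to \cc$ with $\maxstretch(\phi) \le C$.
\end{enumerate}
\end{theorem}

\noindent
The first item answers Problem~\ref{prob:main} in the negative. It has no worst-case counterpart. As noted in~\cite{BS}, if the point $1^{n+1}$ of $\bb$ is exchanged for $0^{n+1}$, then every bijection onto the resulting set has maximum stretch at least $n/2$.

The two bijections are constructed separately, so $\phi$ need not be $\psi^{-1}$, and the constant we obtain is large. Theorem~\ref{thm:main} thus extends each direction of the theorem of~\cite{BCS} to all sets, but it does not reduce the distortion of their bijection for the ball itself.

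Together, the two items allow us to compare any two sets. Rao and Shinkar~\cite{RS} asked for two sets of density $1/2$ such that every bijection from one to the other has large average stretch, in a suitable sense. No such sets exist, whichever distribution on pairs is used for the average.

\begin{corollary}[Any two sets]\label{cor:two}
For all $A,B \subseteq \cc[n+1]$ of size $2^n$ there is a random bijection $f \colon A \to B$ such that for every $z,z' \in A$,
\[
\Ex_f \big[\dist(f(z),f(z'))\big] \le C^2 \cdot \dist(z,z').
\]
\end{corollary}

\noindent
Indeed, take $\phi \colon A \to \cc$ and $\psi \colon \cc \to B$ from Theorem~\ref{thm:main}, and let $f(z) = \psi(\tau(\phi(z)))$, where $\tau$ is a uniformly random automorphism of the cube. The points $\phi(z)$ and $\phi(z')$ are joined by a path with at most $C \cdot \dist(z,z')$ edges, and $\tau$ sends each of these to a uniformly random edge.

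\paragraph{Boolean functions.}
Rao and Shinkar~\cite{RS} constructed a Lipschitz permutation of the cube that takes the majority function to the dictator function. Our proof gives such a permutation for every balanced function.

\begin{corollary}\label{cor:functions}
For every balanced $f \colon \cc[n+1] \to \{0,1\}$ there are permutations $\Phi,\Psi$ of $\cc[n+1]$ with $\maxstretch(\Phi) = O(1)$ and $\avgstretch(\Psi) = O(1)$, such that $\Phi(z)_1 = f(z)$ and $f(\Psi(z)) = z_1$ for all $z$.
\end{corollary}

\paragraph{Halfspaces and the ball.}
By a balanced halfspace we mean a set $\{z \colon \sum_j a_j (-1)^{z_j} > 0\}$, where the sum never vanishes. In~\cite[Section 5]{BCS} it is asked whether such sets are bi-Lipschitz equivalent to the cube, or at least admit a bijection from the cube with constant average stretch. Theorem~\ref{thm:main} answers the latter question affirmatively. In the reverse direction a simple observation gives the optimal constant, which for the ball was also asked for in~\cite{BCS}.

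\begin{proposition}\label{prop:two}
Every balanced halfspace $A \subseteq \cc[n+1]$ admits a bijection $A \to \cc$ with maximum stretch at most $2$. For $A = \bb$ and even $n \ge 2$, this is optimal.
\end{proposition}

\noindent
To prove this, use the well-known linear map $z \mapsto (z_1+z_2, \dots, z_n + z_{n+1})$, variants of which appear in~\cite{BCS,RS}. It is $2$-Lipschitz, and its fibers are the antipodal pairs, each of which meets $A$ exactly once. On the other hand, $1^{n+1}$ has $n+1$ neighbors in $\bb$, whereas its image has only $n$.

\subsection{The Complexity of Distributions}

The interest in average stretch comes from the problem of sampling a given distribution by small circuits~\cite{Vi,LV}. By a theorem of Boppana~\cite{Bop}, a map $\cc \to \cc[n+1]$ in $\mathbf{AC^0}$ has polylogarithmic average stretch. A set requiring larger stretch could therefore not be the bijective image of such a map. The result of~\cite{BCS} rules out this argument for the ball, and Theorem~\ref{thm:main} rules it out for all sets of density $1/2$. Our bijections are not explicit, and we make no claim about their circuit complexity.

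\subsection{Proof Overview}

To map the cube to $A$, we first allow ourselves extra randomness. Give the coordinates independent exponential weights $w_j$, give each point of $A$ a price, and send $x$ to the point $Z(x,w) \in A$ that minimizes weighted distance plus price. With suitable prices, $Z$ is exactly uniform on $A$.

The main step is to show that flipping one bit of $x$ moves $Z$ by $O(1)$ on average. Once all other inputs are fixed, the pair $(x_j,w_j)$ chooses between two values of $Z$, and so carries at most one bit of information about it. There are $n+1$ such pairs, and $Z$ has $n$ bits of entropy. Only one bit is left over, and this forces the pairs to be nearly independent given $Z$. A jump of $Z$ by distance $r$, however, happens only when $r$ coordinates reach their thresholds simultaneously, and near independence makes this rare. The argument is a discrete relative of the use of the Jacobian equation in proofs of Gaussian transport inequalities~\cite{CE}.

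We then remove the extra randomness. On input $y$ we set $x = Gy$ for a sparse, invertible, expanding matrix $G$, and read each $w_j$ from a random table indexed by a few bits of $y$. Distant inputs receive almost independent weights, and the expansion of $G$ keeps nearby inputs from colliding. The resulting map is therefore evenly spread over $A$, and moving its values by $O(1)$ on average yields a bijection.

For the reverse direction we find a sparse linear map with fibers of polynomial size, \emph{each} of which is split almost evenly by $A$. Hall's theorem removes the remaining imbalance, and Hamming codes record the position within a fiber at the cost of $O(1)$ bit flips.

Throughout, $N = n+1$, strings are added over $\F$, and logarithms are natural unless a base is shown. All implicit constants are independent of $A$. We assume that $N$ is sufficiently large, as we may, since no map has stretch more than $N$.

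\section{Proof of the Main Theorem: From the Cube to the Set}

This section proves the first item of Theorem~\ref{thm:main}. Section~\ref{sec:transport} introduces the randomized map $Z$, Section~\ref{sec:g} removes its randomness, and Section~\ref{sec:proof1} derives the bijection. The proofs of five claims are postponed to Section~\ref{sec:missing}.

\subsection{The Transport Partition}\label{sec:transport}

\begin{definition}
A \emph{standard pair} $(x,w)$ consists of a uniform $x \in \cc[N]$ and exponential random variables $w_1,\dots,w_N$ of mean $1$, all independent. Let $d_w(x,z) = \sum_{j \colon x_j \ne z_j} w_j$. Given \emph{prices} $\pi \colon A \to \R$, let $Z(x,w)$ be the point $z \in A$ minimizing $d_w(x,z) + \pi(z)$, with ties broken by a fixed order.
\end{definition}

\noindent
The next claim is a standard fact from semi-discrete optimal transport (see~\cite{AHA}).

\begin{claim}
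There are prices for which $Z(x,w)$ is uniform on $A$ when $(x,w)$ is a standard pair.
\end{claim}

\begin{proof}
The function $\pi \mapsto \Ex[\min_{z \in A} (d_w(x,z) + \pi(z))]$ is continuous and is at most $N + \min_z \pi(z)$. It therefore attains a maximum on the hyperplane $\sum_z \pi(z) = 0$. For every $\pi$, ties have probability zero. By dominated convergence, the derivative in the direction that raises $\pi(z)$ and lowers $\pi(z')$ exists and equals $\Pr[Z=z] - \Pr[Z=z']$. At the maximum these derivatives vanish.
\end{proof}

\noindent
Fix such prices. We need four properties of $Z$, in all of which $(x,w)$ is a standard pair. The first is the main step described in the overview.

\begin{claim}\label{claim:flip}
$\sum_{j=1}^N \Ex[\dist(Z(x,w),Z(x+e_j,w))] \le 400N$.
\end{claim}

\begin{claim}\label{claim:near}
$\Pr[\dist(x,Z(x,w)) > N^{0.6}] \le N^{-9}$.
\end{claim}

\begin{claim}\label{claim:resample}
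Let $w^{(j)}$ be obtained from $w$ by resampling $w_j$ independently. Then
\[
\sum_{j=1}^N \Ex[\dist(Z(x,w),Z(x,w^{(j)}))] = O(N^{0.9}).
\]
\end{claim}

\begin{claim}\label{claim:condition}
For every $z \in A$, every $J \subseteq [N]$ and every value of $w_J = (w_j)_{j \in J}$,
\[
\Pr[Z(x,w) = z \mid w_J] \le 2^{-n} \prod_{j \in J} 2e^{w_j}.
\]
\end{claim}

\subsection{The Mapping $g$}\label{sec:g}

We use the following variant of the usual sparse expanding matrices.

\begin{claim}\label{claim:matrix}
There is an invertible $G_0 \in \F^{N \times N}$ with columns of weight at most $101$, such that $|G_0 \Delta| \ge 10|\Delta|$ whenever $|\Delta| \le N^{0.95}$.
\end{claim}

\noindent
Make the following random choices independently.
\begin{itemize}
\item Let $G$ be obtained from $G_0$ by a uniformly random permutation of the rows.
\item For $j \in [N]$, let $T_j \subseteq [N]$ contain each index independently with probability $N^{-0.9}$.
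\item For $j \in [N]$, let $t_j \colon \{0,1\}^{T_j} \to \R$ be a table of independent exponentials of mean $1$.
\end{itemize}
Define $g \colon \cc[N] \to A$ by
\[
g(y) = Z(Gy, w(y)), \qquad \text{where } w_j(y) = t_j(y|_{T_j}).
\]
If $y$ is uniform, then $(Gy,w(y))$ is a standard pair even after conditioning on $G$ and the sets $T_j$. In particular, this pair is independent of $G$. Expectations below include the three random choices.

\begin{claim}\label{claim:gstretch}
For every $i \in [N]$ and uniform $y$, we have $\Ex[\dist(g(y),g(y+e_i))] = O(1)$.
\end{claim}

\begin{proof}
Condition on $G$ and the sets $T_j$. Passing from $y$ to $y+e_i$ flips the bits of $Gy$ in the support of $Ge_i$, and resamples the weights $w_j$ for which $i \in T_j$. Make these changes one at a time. Each of them starts from a standard pair, so its expected effect is the corresponding summand in Claim~\ref{claim:flip} or Claim~\ref{claim:resample}. A given bit is flipped with probability at most $101/N$ over $G$, and a given weight is resampled with probability $N^{-0.9}$ over $T_j$. The total is at most $\frac{101}{N} \cdot 400N + N^{-0.9} \cdot O(N^{0.9})$.
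\end{proof}

We next show that $g$ is evenly spread. Take a maximal subset of $\cc[N]$ with pairwise distances at least $5$, call its points \emph{centers}, and assign each point of the cube to a nearest center. This partitions the cube into \emph{clusters} of radius at most $4$. The balls of radius $2$ around the centers are disjoint, so there are $O(2^N/N^2)$ clusters.

Call $y$ \emph{good} if $\dist(Gy,g(y)) \le N^{0.6}$ and $\max_j w_j(y) \le 10 \log N$. By Claim~\ref{claim:near}, a uniform $y$ is good with probability at least $1 - 2N^{-9}$. For a cluster $\Gamma$, let
\[
X_\Gamma = \#\{\text{good } y \colon g(y) \in \Gamma\}, \qquad \mu_\Gamma = 2|\Gamma \cap A| .
\]
Thus $\mu_\Gamma$ is the expected size of $g^{-1}(\Gamma)$. Note that $\sum_\Gamma \mu_\Gamma = 2^N$ and $\mu_\Gamma \le 2N^4$.

\begin{claim}\label{claim:spread}
$\Ex \big[\sum_\Gamma (X_\Gamma - \mu_\Gamma)^2\big] = O(2^N)$.
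\end{claim}

\begin{proof}
The expectation equals
\[
\Ex \Big[\sum_\Gamma X_\Gamma^2\Big] - \sum_\Gamma \mu_\Gamma^2 + 2 \sum_\Gamma \mu_\Gamma \big(\mu_\Gamma - \Ex [X_\Gamma]\big).
\]
The numbers $\mu_\Gamma - \Ex[X_\Gamma]$ are nonnegative and add up to at most $2N^{-9} 2^N$, so the last term is $o(2^N)$. Say that an ordered pair $(y,y')$ \emph{collides} if both points are good and $g(y),g(y')$ lie in the same cluster. Then $\sum_\Gamma X_\Gamma^2$ is the number of colliding pairs, and we must bound its expectation by $\sum_\Gamma \mu_\Gamma^2 + O(2^N)$. The pairs with $y = y'$ contribute at most $2^N$. For the others, write $\Delta = y + y'$.

\paragraph{Case 1 ($0 < |\Delta| \le N^{0.95}$).}
Let $F(y)$ be the set of coordinates in which $Gy$ differs from the center of the cluster of $g(y)$. If $y$ is good, then $|F(y)| \le 2N^{0.6}$. At the loss of a factor $2$, we count only colliding pairs with $|F(y')| \le |F(y)|$. Since $F(y')$ is the symmetric difference of $F(y)$ and the support of $G\Delta$, at least half of that support then lies in $F(y)$.

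For uniform $y$, the set $F(y)$ and the event that $y$ is good are determined by $(Gy,w(y))$, and so are independent of $G$. For fixed $\Delta$, the support of $G\Delta$ is a uniformly random set of size $r = |G_0 \Delta| \ge 10|\Delta|$. The probability that at least half of it lies in a given set of size at most $2N^{0.6}$ is at most
\[
2^r (2N^{-0.4})^{r/2} \le (8N^{-0.4})^{5|\Delta|}.
\]
The expected contribution of this case is therefore at most
\[
2 \cdot 2^N \sum_{d \ge 1} N^d (8^5 N^{-2})^d = o(2^N).
\]

\paragraph{Case 2 ($|\Delta| > N^{0.95}$).}
Condition on $G$. Each $T_j$ independently misses the support of $\Delta$ with probability at most $\rho = \exp(-N^{0.05})$. Hence, for a given $J \subseteq [N]$, the probability that this happens exactly for the indices in $J$ is at most $\rho^{|J|}$. On that event $(w(y),w(y'))$ is distributed as a pair $(w,w')$ of exponential weight vectors that agree on $J$ and are otherwise independent.

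For such a pair, let $q_J(x,x')$ be the probability that $\max_j w_j \le 10\log N$ and that $Z(x,w)$ and $Z(x',w')$ lie in the same cluster. As $G$ is invertible, the expected contribution of this case is at most $\sum_J \rho^{|J|} \sum_{x,x'} q_J(x,x')$. When $\max_j w_j \le 10 \log N$, Claim~\ref{claim:condition} gives
\[
\sum_{x'} \Pr[Z(x',w') \in \Gamma \mid w] \le (2N^{10})^{|J|} \mu_\Gamma .
\]
Also $\sum_x \Pr[Z(x,w) \in \Gamma] = \mu_\Gamma$. The contribution is thus at most
\[
\sum_J (2N^{10}\rho)^{|J|} \sum_\Gamma \mu_\Gamma^2 = (1 + 2N^{10}\rho)^N \sum_\Gamma \mu_\Gamma^2 = \sum_\Gamma \mu_\Gamma^2 + o(2^N),
\]
where the last step uses $\sum_\Gamma \mu_\Gamma^2 \le 2N^4 2^N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Item 1}\label{sec:proof1}

\begin{proof}
We first correct $g$ to a map $h \colon \cc[N] \to A$ that is exactly two-to-one. Give each point of $A$ two slots, so that a cluster $\Gamma$ has $\mu_\Gamma$ slots. For each $\Gamma$, place $\min(X_\Gamma,\mu_\Gamma)$ of the good points of $g^{-1}(\Gamma)$ in distinct slots of $\Gamma$. Then match the remaining points of $\cc[N]$ with the remaining slots. Let $h(y)$ be the owner of the slot of $y$.

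A point placed in the first stage has $\dist(g(y),h(y)) \le 8$. At most $\sum_\Gamma |X_\Gamma - \mu_\Gamma|$ points remain for the second stage. By Claim~\ref{claim:spread} and the Cauchy--Schwarz inequality, the expectation of this sum is
\[
O\Big(\sqrt{(2^N/N^2) \cdot 2^N}\Big) = O(2^N/N).
\]
All distances are at most $N$, so $\Ex[\dist(g(y),h(y))] = O(1)$ for uniform $y$.

Let $\sigma_i$ be the average of $\dist(h(y),h(y+e_i))$ over $y$. By Claim~\ref{claim:gstretch} and the triangle inequality, $\Ex[\sigma_i] = O(1)$ for every $i$. Fix the random choices so that $\frac1n \sum_{i \le n} \sigma_i + 2\sigma_N = O(1)$.

We pass from $h$ to a bijection by the matching argument of~\cite{BS}. Join each $x \in \cc$ to $h(x \circ 0)$ and $h(x \circ 1)$, where $\circ$ denotes concatenation. This is a $2$-regular bipartite multigraph between $\cc$ and $A$, so it has a perfect matching $\psi$. For uniform $x \in \cc$ and $b \in \{0,1\}$, the average distance between $\psi(x)$ and $h(x \circ b)$ is at most $\sigma_N$. Therefore
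\[
\avgstretch(\psi) \le \frac1n \sum_{i \le n} \sigma_i + 2\sigma_N = O(1). \qedhere
\]
\end{proof}

\subsection{Proof of Missing Claims}\label{sec:missing}

We first describe $Z$ geometrically. For $z \in \cc[N]$, write $\bar z_j = (-1)^{z_j}$. Encode a standard pair by the vector $u \in \R^N$ with $u_j = \bar x_j w_j$. Its coordinates are independent with density $p(t) = \frac12 e^{-|t|}$, and $d_w(x,z) = \frac12 \sum_j (|u_j| - \bar z_j u_j)$. Let $S(z,z')$ be the set of coordinates in which $z$ and $z'$ differ. Then $z$ is a minimizer exactly when $u$ lies in the polyhedron
\begin{equation}\label{eq:cell}
V_z = \Big\{ u \colon \sum_{j \in S(z,z')} \bar z_j u_j \ge \pi(z) - \pi(z') \text{ for all } z' \in A \setminus \{z\} \Big\}.
\end{equation}
Increasing any of the quantities $\bar z_j u_j$ keeps a point inside $V_z$.

Now fix $j$ and the remaining coordinates $u_{-j}$. For almost every $u_{-j}$ there is a unique best point $z^+ \in A$ among those with $\bar z_j = 1$, and a unique best point $z^-$ among those with $\bar z_j = -1$. Neither depends on $u_j$. Hence there is a \emph{threshold} $\theta_j = \theta_j(u_{-j})$ such that $Z = z^+$ for $u_j > \theta_j$ and $Z = z^-$ for $u_j < \theta_j$. Define the \emph{jump} and the \emph{slack} of coordinate $j$ by
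\[
r_j = \dist(z^+,z^-), \qquad s_j = |u_j - \theta_j| .
\]
If the $j^{\text{th}}$ coordinate is constant on $A$, we take $\theta_j = \pm\infty$ accordingly, and $r_j = 0$.

\begin{proof}[Proof of Claim~\ref{claim:flip}]
Flipping $x_j$ negates $u_j$, and this changes $Z$ exactly when $|u_j| > |\theta_j|$, up to a null event. So we have to bound $\sum_j \Ex[r_j e^{-|\theta_j|}]$. Put $\delta = 1/(100N)$, and let
\[
R = \max\big\{ r \in \{0,\dots,N\} \colon \text{at least $r$ indices $j$ satisfy } s_j \le r\delta \big\}.
\]

\paragraph{Step 1 (few slacks are small).}
We show that $\Ex[R] \le 3.5$. Let $v_j = \bar Z_j u_j$. Let $P_j$ be the conditional law of $v_j$ given $(Z,u_{-j})$, and let $Q_j$ be its conditional law given $(Z,u_{<j})$. Both have densities. Since the coordinates of $u$ are independent, the chain rule for mutual information gives
\[
\Ex[\KL(P_j \,\|\, Q_j)] = I(u_j; Z,u_{-j}) - I(u_j; Z,u_{<j}) = I(u_j; Z \mid u_{-j}) - I(u_j; Z \mid u_{<j}),
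\]
where $\KL$ is relative entropy. The first term on the right is at most $\log 2$, because $Z$ takes at most two values given $u_{-j}$. The second terms add up to $I(u;Z) = H(Z) = (N-1)\log 2$. Hence
\begin{equation}\label{eq:onebit}
\sum_{j=1}^N \Ex[\KL(P_j \,\|\, Q_j)] \le \log 2 .
\end{equation}
(The left hand side is Han's dual total correlation~\cite{Han} of $u$ given $Z$.)

Consider the quantiles $U_j = P_j((-\infty,v_j])$ and $U'_j = Q_j((-\infty,v_j])$. They have three properties.
\begin{enumerate}[label=(\roman*)]
\item \emph{The variables $U'_1,\dots,U'_N$ are independent and uniform on $[0,1]$.} This is Rosenblatt's transformation~\cite{Ros}: $U'_j$ is uniform given $(Z,u_{<j})$, which determines $U'_1,\dots,U'_{j-1}$.

\item \emph{$U_j \le s_j$.} The law $P_j$ is the density $p$ conditioned on $(\tau,\infty)$, where $\tau = \bar Z_j \theta_j$, and $s_j = v_j - \tau$. The density of $P_j$ is at most $1$, since $p(t) \le \int_t^\infty p \le \int_\tau^\infty p$ for $t \ge \tau$.

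\item \emph{$\Pr[U'_j \ge 4U_j] \le \Ex[\KL(P_j \,\|\, Q_j)]$.} Suppose that a half-line has mass $a > 0$ under $P_j$ and mass $b \ge 4a$ under $Q_j$. By the data processing inequality,
\[
\KL(P_j \,\|\, Q_j) \ge a \log\frac ab + (1-a)\log\frac{1-a}{1-b} \ge a\Big(\frac ba - 1 - \log \frac ba\Big) \ge a .
\]
So $U'_j \ge 4U_j$ implies $U_j \le \KL(P_j \,\|\, Q_j)$. Given $(Z,u_{-j})$, this divergence is fixed and $U_j$ is uniform, which proves the bound.
\end{enumerate}
Let $L$ be the number of indices with $U'_j \ge 4U_j$. By (iii) and~\eqref{eq:onebit}, $\Ex[L] \le \log 2$. If $R = r > 2L$, then by (ii) at least $r/2$ indices satisfy $U'_j \le 4r\delta$. By (i), the number of such indices is binomial with mean $r/25$. By the Chernoff bound it reaches $r/2$ with probability at most $(2e/25)^{r/2} \le 2^{-r}$. Therefore
\[
\Ex[R] \le 2\Ex[L] + \sum_{r \ge 1} r2^{-r} \le 2\log 2 + 2 < 3.5 .
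\]

\paragraph{Step 2 (large jumps produce many small slacks).}
Fix distinct $z,z' \in A$, and write $S = S(z,z')$. The \emph{wall} $W = V_z \cap V_{z'}$ lies in the hyperplane $\sum_{j \in S} \bar z_j u_j = \pi(z) - \pi(z')$. Let
\[
m(z,z') = \frac{1}{\sqrt{|S|}} \int_W \prod_{i=1}^N p(u_i) \, d\sigma(u),
\]
where $\sigma$ is the surface measure of that hyperplane. For $j \in S$, deleting the $j^{\text{th}}$ coordinate multiplies surface measure by $1/\sqrt{|S|}$. Up to a null set, it maps $W$ onto the set of $u_{-j}$ for which $\{z^+,z^-\} = \{z,z'\}$, and the deleted coordinate equals $\theta_j$. Thus
\[
m(z,z') = \Ex\big[p(\theta_j) \cdot \mathbf{1}_{\{z^+,z^-\} = \{z,z'\}}\big] \qquad \text{for each } j \in S .
\]
Since $e^{-|t|} = 2p(t)$, it follows that
\begin{equation}\label{eq:walls}
\sum_{j=1}^N \Ex[r_j e^{-|\theta_j|}] = \sum_{(z,z')} |S(z,z')|^2 \, m(z,z'),
\end{equation}
where the sum on the right is over ordered pairs.

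To the ordered pair $(z,z')$ attach the \emph{prism} $\{ q + t\bar z \colon q \in W,\ 0 < t \le \delta\}$. The component of $\bar z$ normal to the wall has length $\sqrt{|S|}$, and the density of $u$ at $q + t\bar z$ is at least $e^{-N\delta}$ times its density at $q$. So the prism has probability at least $e^{-0.01} \delta |S| \, m(z,z')$.

The prisms are disjoint up to null sets. Indeed, a point $u = q + t\bar z$ of the prism satisfies all the inequalities in~\eqref{eq:cell} strictly, so it determines $z$. It also determines $q$, since $t$ is the largest number with $u - t\bar z \in V_z$. Finally, two different walls of $V_z$ have different sets $S$, so they meet in dimension at most $N-2$.

At the point $u = q + t\bar z$, decreasing $\bar z_j u_j$ by more than $t|S|$ for a single $j \in S$ violates the inequality in~\eqref{eq:cell} indexed by $z'$. Hence $s_j \le |S|\delta$ for all $j \in S$, which means that $R \ge |S|$ almost everywhere on the prism. Summing over the prisms,
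\[
\Ex[R] \ge e^{-0.01} \delta \sum_{(z,z')} |S(z,z')|^2 \, m(z,z').
\]
By Step 1, the sum in~\eqref{eq:walls} is at most $3.5 \, e^{0.01}/\delta \le 400N$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:near}]
We use Maurey's infimum convolution method~\cite{Mau}. For every $\gamma \colon \cc[N] \to \R$ we claim that
\begin{equation}\label{eq:tau}
\Ex_{x,w}\Big[\exp \min_{z \in \cc[N]} \big(\gamma(z) + \tfrac12 d_w(x,z)\big)\Big] \cdot \Ex_{z \sim \cc[N]}\big[e^{-\gamma(z)}\big] \le 1 .
\end{equation}
In dimension $1$ we may assume that $\gamma(0) = 0$ and $\gamma(1) = t \ge 0$. The two factors are then $(3-e^{-t})/2$ and $(1+e^{-t})/2$. Their sum is $2$, so their product is at most $1$.

For the induction step, let $\tilde\gamma(b) = -\log \Ex_{z'}[e^{-\gamma(z' \circ b)}]$ for $b \in \{0,1\}$. Fix $(x_N,w_N)$, restrict the minimum to $z_N = b$, and apply the induction hypothesis. Taking the better $b$ shows that the conditional expectation in the first factor is at most $\exp \min_b (\tilde\gamma(b) + \frac12 w_N \mathbf{1}_{x_N \ne b})$. The one-dimensional case, applied to $\tilde\gamma$, now gives~\eqref{eq:tau}.

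Take $\gamma = \pi/2$ on $A$, and let $\gamma$ increase to infinity outside $A$. Since $Z$ is uniform on $A$ and $A$ has density $1/2$, in the limit we get
\[
\Ex\big[e^{(d_w(x,Z) + \pi(Z))/2}\big] \cdot \Ex\big[e^{-\pi(Z)/2}\big] \le 2 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cost}
\Ex\big[e^{d_w(x,Z)/4}\big] \le \sqrt2 .
\end{equation}
Now $\dist(x,Z) \le \#\{j \colon w_j \le N^{-1/2}\} + \sqrt N \, d_w(x,Z)$. The first term is binomial with mean at most $\sqrt N$. By the Chernoff bound and~\eqref{eq:cost}, each of the two terms exceeds $N^{0.6}/2$ with probability $\exp(-\Omega(N^{0.1}))$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:resample}]
Let $\eta = N^{-0.1}$. Given $u_{-j}$, resampling $w_j$ changes $Z$ with probability
\[
e^{-|\theta_j|}(1 - e^{-|\theta_j|}),
\]
and then it moves $Z$ by $r_j$. When $|\theta_j| \le \eta$ this probability is at most $\eta e^{-|\theta_j|}$. By Claim~\ref{claim:flip}, the events $|\theta_j| \le \eta$ therefore contribute at most $400\eta N$ to the sum.

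If $|\theta_j| > \eta$, then $Z$ is constant for $u_j \in [-\eta,\eta]$, and $x_j \ne Z_j$ on one half of this interval. Given such a $u_{-j}$, the expected contribution of coordinate $j$ to $d_w(x,Z)$ is at least $\frac12\int_0^\eta t e^{-t}\,dt \ge \eta^2/12$. By~\eqref{eq:cost} we have $\Ex[d_w(x,Z)] = O(1)$, and so
\[
\sum_j \Pr[|\theta_j| > \eta] = O(\eta^{-2}).
\]
By Claim~\ref{claim:near}, the points $Z(x,w)$ and $Z(x,w^{(j)})$ are within distance $2N^{0.6}$ of each other, except with probability $2N^{-9}$. Altogether the sum is at most
\[
400\eta N + O(N^{0.6}\eta^{-2}) + N^2 \cdot 2N^{-9} = O(N^{0.9}). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:condition}]
For $a \in \R^J$, let $\beta(a)$ be the probability that $u \in V_z$ given that $\bar z_j u_j = a_j$ for all $j \in J$. By~\eqref{eq:cell}, $\beta$ is nondecreasing in each variable. Let $a$ be the given value of $w_J$. The probability in the claim is at most $\beta(a)$, while
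\[
2^{-n} = \Pr[u \in V_z] \ge \beta(a) \cdot \Pr[\bar z_j u_j \ge a_j \text{ for all } j \in J] = \beta(a) \prod_{j \in J} \tfrac12 e^{-a_j}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:matrix}]
Let each column of a matrix $G_1$ be the sum of $100$ uniformly random unit vectors, all independent. If $1 \le |\Delta| = d \le N^{0.95}$, then $G_1\Delta$ is a sum of $100d$ such vectors. Given its predecessors, each of these repeats one of them with probability at most $100N^{-0.05}$. The probability of at least $40d$ repetitions is thus at most
\[
2^{100d}(100N^{-0.05})^{40d} = \big(O(N^{-2})\big)^d .
\]
With fewer repetitions, $|G_1\Delta| \ge 20d$. There are at most $N^d$ vectors of weight $d$, so by the union bound some $G_1$ satisfies $|G_1\Delta| \ge 20|\Delta|$ whenever $|\Delta| \le N^{0.95}$.

Now let $G_0 = G_1 + D$, where $D$ is diagonal. The $i^{\text{th}}$ leading principal minor of $G_0$ is an affine function of $D_{ii}$, whose slope is the preceding minor. We can therefore choose $D_{11},\dots,D_{NN}$ in turn so that all these minors equal $1$. Then $G_0$ is invertible, and $|G_0\Delta| \ge |G_1\Delta| - |\Delta|$.
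\end{proof}

\section{Proof of the Main Theorem: From the Set to the Cube}

This section proves the second item of Theorem~\ref{thm:main}, and then Corollary~\ref{cor:functions}. We set $k = \lfloor \frac13 \log_2 N \rfloor$.

\subsection{A Sparse Linear Map with Balanced Fibers}

For $F \colon \F^m \to \R$, let $\Lambda(F) = \log \Ex_y[e^{F(y)}]$, where $y$ is uniform. For a linear surjection $M$ defined on $\F^m$, let $M_*F(z) = \sum_{y \colon My = z} F(y)$. We choose the kernel of $M$ one vector at a time, as in the greedy constructions of linear codes in~\cite{Coh,GHSZ}. The additional requirement here is that $M$ be sparse.

\begin{claim}\label{claim:round}
Let $N/2 \le m \le N$ and $F \colon \F^m \to \R$. There is a linear surjection $M \colon \F^m \to \F^{m-k}$ with columns of weight at most $3$, such that $2^{-k}\Lambda(M_*F) \le \Lambda(F) + N^{-3}$.
\end{claim}

\begin{proof}
Given $v_1,\dots,v_t \in \F^m$, the \emph{label} of a coordinate $j$ is $((v_1)_j,\dots,(v_t)_j) \in \F^t$. Call the sequence \emph{rich} if every label is taken by at least $m3^{-t}$ coordinates. For $t \le k$ this number is at least $N^{0.4} \ge 2^k$. If $t < k$ and the sequence is rich, then by Hoeffding's inequality a uniformly random $v_{t+1}$ keeps it rich with probability at least
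\[
1 - 2^{k+1}\exp(-N^{0.4}/18) \ge \exp(-N^{-3}).
\]
Let $F_0 = F$ and $F_{t+1}(y) = F_t(y) + F_t(y + v_{t+1})$. For uniform $v_{t+1}$ the points $y$ and $y+v_{t+1}$ are independent, so the average of $e^{\Lambda(F_{t+1})}$ is $e^{2\Lambda(F_t)}$. Hence some rich extension satisfies $\Lambda(F_{t+1}) \le 2\Lambda(F_t) + N^{-3}$. Starting from the empty sequence, we obtain a rich sequence $v_1,\dots,v_k$ with $2^{-k}\Lambda(F_k) \le \Lambda(F) + N^{-3}$.

All labels occur, so these vectors are linearly independent, and $F_k(y)$ is the sum of $F$ over the coset of their span that contains $y$. It remains to describe the span by $m-k$ equations in which every variable appears at most three times. Let $I_\ell$ be the set of coordinates with label $\ell \in \F^k$.
\begin{itemize}
\item For every $\ell$ and every two consecutive elements $j,j'$ of $I_\ell$, take the equation $y_j = y_{j'}$. This gives $m - 2^k$ equations.
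\item For every $\ell$ that is not a unit vector, take the equation $y_{\min I_\ell} = \sum_{t \colon \ell_t = 1} y_{j(t,\ell)}$. Here the coordinates $j(t,\ell) \in I_{e_t}$ are chosen to be distinct, which is possible since $|I_{e_t}| \ge 2^k$. This gives $2^k - k$ equations.
\end{itemize}
A variable appears in at most two equations of the first kind and one of the second. Together the equations say that $y_j$ is a linear function of the label of $j$, that is, that $y$ lies in the span of $v_1,\dots,v_k$. Their matrix $M$ has a kernel of dimension $k$, so it is onto, and $M_*F(My) = F_k(y)$.
\end{proof}

\begin{claim}\label{claim:fibers}
Let $K = 20k$. There is a linear surjection $M \colon \F^N \to \F^{N-K}$ with columns of weight at most $3^{20}$, each of whose fibers contains between $(1 - \frac1N)2^{K-1}$ and $(1+\frac1N)2^{K-1}$ points of $A$.
\end{claim}

\begin{proof}
Let $N - 10k \le m \le N$, and let $f \colon \F^m \to [-1,1]$ have mean zero. By Hoeffding's lemma, $F = f/N$ satisfies $\Lambda(F) \le 1/(2N^2)$. Ten successive applications of Claim~\ref{claim:round} give a surjection $M'$ onto $\F^{m-10k}$, with columns of weight at most $3^{10}$, such that
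\[
2^{-10k}\Lambda(M'_*F) \le \frac{1}{2N^2} + \frac{10}{N^3}.
\]
Every value of $M'_*F$ is at most $\Lambda(M'_*F) + N$, and $2^{10k} = \Omega(N^{10/3})$. So the average of $f$ on any fiber of $M'$ is at most
\[
\frac{1}{2N} + \frac{10}{N^2} + \frac{N^2}{2^{10k}} \le \frac1N .
\]

Apply this first to $f = 2 \cdot \mathbf{1}_A - 1$, obtaining $M'$. Let $f'(z)$ be the average of $f$ on the fiber over $z$, so that $f' \le 1/N$. Apply it again to $-f'$, obtaining $M''$, and let $M = M''M'$. The average of $f$ on a fiber of $M$ equals the average of $f'$ on a fiber of $M''$, and so lies in $[-\frac1N,\frac1N]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Item 2}

Let $M$ be as in Claim~\ref{claim:fibers}, and let $m = N - K$. The following claim lets us append $K-1$ arbitrary bits to a string at constant cost.

\begin{claim}\label{claim:hamming}
There is a bijection $\iota \colon \cc[m] \times \cc[K-1] \to \cc$ such that for all $z,z',s,s'$,
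\[
\dist(\iota(z,s),\iota(z',s')) \le 3 \cdot \dist(z,z') + 40 .
\]
\end{claim}

\begin{proof}
Index $2^a - 1$ coordinates by the nonzero vectors of $\F^a$. The Hamming code consists of the words whose support adds up to zero, and has dimension $2^a - 1 - a$. For each $\ell \in \F^a$ of weight at least $2$, choose $t$ with $\ell_t = 1$ and take the codeword with support $\{\ell, e_t, \ell + e_t\}$. Ordering by the weight of $\ell$ shows that these words are linearly independent, so they form a basis. Encoding in this basis is a $3$-Lipschitz map $c$. Let $\xi(s)$ be the unit vector indexed by $s \in \F^a$, with $\xi(0) = 0$. Then $(z,s) \mapsto c(z) + \xi(s)$ is a bijection $\F^{2^a-1-a} \times \F^a \to \F^{2^a-1}$, and changing $s$ alters at most two bits of its output.

Split the $K-1$ bits into $20$ blocks, each of length $a \in \{k-1,k\}$. Give each block its own $2^a - 1 - a$ coordinates of $\cc[m]$, which is possible as $20 \cdot 2^k \le m$. Apply the bijection above to each block, and copy the other coordinates.
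\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item 2]
Form a bipartite graph between $A$ and $\cc[m] \times \cc[K-1]$, joining $y$ to $(z,s)$ when $\dist(My,z) \le 1$. Both sides have $2^n$ vertices. We check Hall's condition.

For $S \subseteq \cc[m]$, let $\partial S$ be the set of points at distance exactly $1$ from $S$, and let $\kappa = \min(|S|, 2^m - |S|)$. By the edge-isoperimetric inequality for the cube, at least $\kappa$ edges leave $S$, so $|\partial S| \ge \kappa/N$. Apply Claim~\ref{claim:fibers} to the fibers over $S$ or over its complement, whichever is smaller. This gives
\[
|A \cap M^{-1}(S)| \le 2^{K-1}\Big(|S| + \frac{\kappa}{N}\Big) \le 2^{K-1}|S \cup \partial S| .
\]
A subset of $A$ whose image under $M$ is $S$ has exactly $2^{K-1}|S \cup \partial S|$ neighbors. Hence there is a perfect matching $y \mapsto (z(y),s(y))$.

Let $\phi(y) = \iota(z(y),s(y))$. This is a bijection from $A$ to $\cc$, and
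\begin{equation}\label{eq:final}
\dist(\phi(y),\phi(y')) \le 3\big(\dist(My,My') + 2\big) + 40 \le 3^{21} \cdot \dist(y,y') + 46 .
\end{equation}
Thus $\maxstretch(\phi) \le 3^{21} + 46$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:functions}]
Let $A_b = f^{-1}(b)$. A matrix $M$ that satisfies Claim~\ref{claim:fibers} for $A_1$ also satisfies it for $A_0$. Construct $\phi_b \colon A_b \to \cc$ as above, with the same $M$ and $\iota$ for both values of $b$, and let $\Phi(y) = f(y) \circ \phi_{f(y)}(y)$. The estimate~\eqref{eq:final} holds equally when $y$ and $y'$ lie in different sets, so $\maxstretch(\Phi) = O(1)$.

Next, take $\psi_b \colon \cc \to A_b$ from the first item of Theorem~\ref{thm:main}, and let $\Psi(b \circ x) = \psi_b(x)$. The edges in the first direction form a $1/N$ fraction of all edges, and each is stretched by at most $N$. Hence $\avgstretch(\Psi) \le C+1$.
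\end{proof}

\section{Concluding Remarks and Open Problems}

\subsubsection*{One bijection for both directions.}
Each of our constructions uses a sparse matrix whose inverse images we do not control. For this reason we do not know whether the two items of Theorem~\ref{thm:main} can be achieved by the same map, even on average.

\begin{problem}
Does every $A \subseteq \cc[n+1]$ of size $2^n$ admit a bijection $\psi \colon \cc \to A$ with $\avgstretch(\psi) = O(1)$, such that the sum of $\dist(\psi^{-1}(z),\psi^{-1}(z'))$ over all edges $\{z,z'\}$ inside $A$ is $O(n2^n)$?
\end{problem}

\subsubsection*{Maximum stretch for halfspaces.}
The question of~\cite{BCS} whether all balanced halfspaces are uniformly bi-Lipschitz equivalent remains open. Theorem~\ref{thm:main} and Proposition~\ref{prop:two} show that a counterexample cannot be detected by the average stretch from the cube alone, or by the maximum stretch to the cube alone.

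\subsubsection*{The value of the constant.}
We made no attempt to optimize $C$. The strings of even weight require average stretch at least $2$, and, as in~\cite{BS}, we know of no set that requires more. It would be interesting to find the best constant in each item of Theorem~\ref{thm:main}.

\end{document}
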